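\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\epsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\let\phi\varphi

\title[Rational points on odd genus two curves]{The average number of rational points on odd genus two curves is at most $20/3$}
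\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that genus two curves over $\Q$ with a marked rational Weierstrass point, ordered by height, have at most $20/3$ rational points on average. Alpoge proved that this average is finite, and Yu--Yuan--Zhou bounded it by $7.68\cdot 10^{15}$. The expected value is $1$. Our main step is that $100\%$ of these curves have at most $5\cdot 3^{r-1}$ rational points, where $r$ is the Mordell--Weil rank. We prove this by comparing rational points with morphisms to the generic curve of the family. The same argument bounds the average by $11$ for odd hyperelliptic curves of any genus $g\geq 3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The genus two curve $y^2-y=x^5-x$ has seventeen known rational points, one of which is $(30,4930)$ (see \cite{BMSST}). Such curves are believed to be rare: a typical genus two curve with a rational Weierstrass point should have no other rational point. The known upper bounds are very far from this, even on average. In this paper we bring the bound for the average below $7$.

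For $g\geq 2$, let $\F_g$ be the set of polynomials
$$f(x)=x^{2g+1}+a_2x^{2g-1}+\cdots+a_{2g+1}\in\Z[x]$$
of nonzero discriminant, ordered by $H(f):=\max_i|a_i|^{1/i}$. Let $C_f$ be the smooth projective model of $y^2=f(x)$, let $J_f$ be its Jacobian, and let $r(f)$ be the rank of $J_f(\Q)$. For a function $\Phi\geq 0$ on $\F_g$, put
$$\Avg_{\F_g}(\Phi):=\limsup_{T\to\infty}\frac{\sum_{H(f)\leq T}\Phi(f)}{\sum_{H(f)\leq T}1}.$$

Alpoge \cite{Al} proved that $\Avg_{\F_2}(\#C_f(\Q))<\infty$. Yu, Yuan, and Zhou \cite[Theorem 1.8]{YYZ} have since proved that $\Avg_{\F_g}(\#C_f(\Q))\leq 3\cdot 10^{13}g^8$ for all $g\geq 2$. In genus two this is $7.68\cdot 10^{15}$, and it is the best bound we know of in the literature.

\begin{thm}\label{main}
$$\Avg_{\F_2}(\#C_f(\Q))\leq\frac{20}{3}.$$
\end{thm}

The large factor in \cite{YYZ} comes from an estimate valid for every curve. We show that it disappears once a set of density zero is discarded.

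\begin{thm}\label{typical}
For $100\%$ of $f\in\F_2$ we have $\#C_f(\Q)\leq 5\cdot 3^{r(f)-1}$.
\end{thm}

\begin{cor}\label{proportions}
The set of $f\in\F_2$ with $\#C_f(\Q)\leq 5$ has lower density at least $5/8$. The set with $\#C_f(\Q)\leq 15$ has lower density at least $23/26$.
\end{cor}

For comparison, Bhargava--Gross \cite{BG} showed that more than a quarter of these curves have fewer than $20$ rational points, and Romano--Thorne \cite{RT} showed that a positive proportion have only one.

The method works in every genus.

\begin{thm}\label{higher}
Let $g\geq 3$. For $100\%$ of $f\in\F_g$ we have $\#C_f(\Q)\leq 5\cdot 2^{r(f)}-4$. Moreover $\Avg_{\F_g}(\#C_f(\Q))\leq 11$.
\end{thm}

For very large $g$ one does better by combining \cite{YYZ} with the theorem of Poonen--Stoll \cite{PS} that the proportion of curves with a second rational point decays exponentially in $g$. For each fixed $g\geq 2$ the average is expected to be exactly $1$. We do not prove this for any $g$.

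\section{Notation, previous results, and outline of the argument}

\subsection{Notation.}
We fix $g\geq 2$, and all implied constants may depend on $g$. Put $h(f):=1+\log H(f)$. Densities are taken with respect to $H$, and ``for $100\%$'' means ``outside a set of density zero''. The zero set of a nonzero polynomial in the $a_i$ has density zero.

We regard $C_f$ as a subvariety of $J_f$ via $P\mapsto[P-\infty]$, so that the hyperelliptic involution is $P\mapsto -P$. Let $\hat h$ be the N\'eron--Tate height attached to the symmetric theta divisor $\Theta=C_f+\cdots+C_f$ ($g-1$ summands). It makes $J_f(\Q)\otimes\R$ a Euclidean space with $|P|^2=\pair{P}{P}=\hat h(P)$. In any Euclidean space, $\theta_{v,w}$ is the angle between $v$ and $w$.

Let $K:=\Q(a_2,\ldots,a_{2g+1})$, with the $a_i$ indeterminates. We write $C\subseteq J$, without subscripts, for the \emph{generic curve} over $K$ and its Jacobian. On $C\times C$ we have the diagonal $\Delta$ and the divisors
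$$F_1:=\{\infty\}\times C,\qquad F_2:=C\times\{\infty\},\qquad \Pi:=F_1+F_2-\Delta.$$
They satisfy $F_i^2=F_i\cdot\Pi=0$, $F_1\cdot F_2=1$, and $\Pi^2=-2g$.

For $0\leq\tau<1$, let $L(r,\tau)$ be the largest number of nonzero vectors in $\R^r$ such that $\cos^2\theta_{v,w}\leq\tau$ for any two of them. Finally, put
$$\gamma:=\frac{12}{23}\quad\text{if }g=2,\qquad\qquad\gamma:=\frac{13}{36}\quad\text{if }g\geq 3.$$
In both cases $\gamma>1.01/g$.

\subsection{Previous results.}
Our information about ranks comes from Selmer groups.

\begin{thm}[Bhargava--Gross {\cite[Theorem 1.1]{BG}}, Romano--Thorne {\cite[Theorem 1.1]{RT}}]\label{selmer}
The average of $\#\Sel_2(J_f)$ over $\F_g$ is $3$, and the average of $\#\Sel_3(J_f)$ over $\F_2$ is $4$. In particular $\Avg_{\F_g}(2^{r(f)})\leq 3$ and $\Avg_{\F_2}(3^{r(f)})\leq 4$.
\end{thm}

These averages are stated in \emph{loc.\ cit.} for minimal $f$, meaning that no prime $p$ has $p^{2i}\mid a_i$ for all $i$. Every $f$ arises uniquely from a minimal one by a scaling $a_i\mapsto n^{2i}a_i$ with $n\geq 1$. This preserves the curve and multiplies $H$ by $n^2$, so summing over $n$ gives the statement above.

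We use two results of Yu--Yuan--Zhou. The first makes explicit the uniform bound of Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Ku}. We need it only to discard sets of small density.

\begin{thm}[{\cite[Theorem 1.3]{YYZ}}]\label{uniform}
For all $f\in\F_g$,
$$\#C_f(\Q)\leq 10^{13}g^8\Big(1+\frac{5}{4\sqrt g}\Big)^{r(f)}\ll 1.9^{r(f)}.$$
\end{thm}

The second is a quantitative form of Vojta's inequality.

\begin{thm}[{\cite[Theorem 1.9]{YYZ}}]\label{vojta}
There is a constant $B_0=B_0(g)$ with the following property. If $f\in\F_g$ and $P,Q\in C_f(\Q)$ satisfy $\hat h(P)\geq B_0h(f)$ and $|Q|\geq 10^5g^{5/2}|P|$, then $\cos\theta_{P,Q}\leq\sqrt{1.01/g}$.
\end{thm}

In \cite{YYZ} the lower bound on $\hat h(P)$ is a multiple of the admissible volume $\bar\omega_a^2$. As recalled in \cite[\S1.2]{YYZ}, $\bar\omega_a^2\leq 12h_{\mathrm{Fal}}(J_f)+O(1)$. Also $h_{\mathrm{Fal}}(J_f)\leq O(h(f))$, by the comparison of the Faltings height with a height on the moduli space (see e.g.\ \cite{Pa}). This gives the form stated here.

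Next is a density one case of the Lang--Silverman conjecture.

\begin{thm}[Laga--Thorne {\cite[Theorem 1.4]{LT}}]\label{lagathorne}
Let $\eps>0$. For $100\%$ of $f\in\F_g$, every nonzero $P\in J_f(\Q)$ satisfies $\hat h(P)\geq\big(\frac{3g-1}{2}-\eps\big)\log H(f)$.
\end{thm}

Finally, we need two facts about the generic curve. The first holds because the generic $f$ has Galois group $S_{2g+1}$.

\begin{thm}[Zarhin \cite{Za}, Poonen--Stoll {\cite[Theorem 7.1]{PS}}]\label{generic}
We have $\End(J_{\Kbar})=\Z$. The only torsion points of $J(\Kbar)$ lying on $C$ are the Weierstrass points.
\end{thm}

\subsection{Outline of the argument.}
Call a rational point \emph{small} if its height is at most a large constant times $h(f)$, and \emph{large} otherwise. As in \cite{Al}, we bound the number of points by a packing argument. The arguments of \cite{Al} and \cite{YYZ} cut the points into many ranges of height and count each range separately, which is expensive. We use only two packings, one for all the small points and one for all the large points.

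Both rest on a fact about the generic curve: two nonconstant maps $\phi\neq\pm\psi$ from a curve to $C$ satisfy $\cos^2\theta_{\phi,\psi}\leq\gamma$, whatever their degrees. In genus two the angle is more than $43.7^\circ$.

For large points, this fact makes certain divisors on $C\times C$ ample. The resulting height inequalities cover the whole range between Mumford's gap principle \cite{Mu}, which treats points of similar height, and Vojta's inequality, which treats points of very different heights.

For small points the error terms in these inequalities are too big. However, by Theorem \ref{lagathorne}, the linear relations among small points have bounded coefficients. If one system of relations occurs for a positive proportion of $f$, then Hilbert's irreducibility theorem forces it to occur among nonconstant maps to $C$. We then pack these maps instead of the points. In rank two a local computation saves one more pair of points.

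Some of these ideas have a history. Kani \cite{Ka} counted maps between curves by packing. The use of adjunction to bound self-intersections on $C\times C$ appears in Vojta's \cite{Vo}. Bounding relations by means of a height lower bound is a device of Masser \cite{Ma}. Studying tuples of rational points through subvarieties of fibre powers goes back to Caporaso--Harris--Mazur \cite{CHM}.

We have no repulsion between a small point and a large point, so the two counts are simply added. To reach the average $1$, one would have to show that both classes are almost always empty, and a packing argument cannot do that.

\section{The partition}\label{partition}

Call $f\in\F_g$ \emph{good} if $\hat h(P)\geq h(f)$ for every nonzero $P\in J_f(\Q)$. By Theorem \ref{lagathorne}, $100\%$ of $f$ are good. For a parameter $B\geq 1$, let
\begin{align*}
\I_f&:=\{P\in C_f(\Q)-\{\infty\}: y(P)>0,\ \hat h(P)\leq Bh(f)\},\\
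\II_f&:=\{P\in C_f(\Q)-\{\infty\}: y(P)>0,\ \hat h(P)>Bh(f)\}.
\end{align*}
These are the small and the large points, taken up to sign. If $f$ is good, then $J_f(\Q)$ is torsion-free, so no rational point has $y=0$. Hence
\begin{equation}\label{count}
\#C_f(\Q)=1+2\,\#\I_f+2\,\#\II_f.
\end{equation}
We will treat one rank $r$ at a time, and choose $B$ in terms of $g$ and $r$.

\section{Proof of Theorem \ref{main}}

The genus $g\geq 2$ is arbitrary unless we say otherwise.

\subsection{Maps to the generic curve.}
In this subsection we work over $\Kbar$. Let $Y$ be a smooth connected projective curve. The group $\Mor(Y,J)$, taken modulo constant maps, is $\Hom(\Jac Y,J)$. On the latter we have the positive definite symmetric form
$$\pair{\alpha}{\beta}:=\alpha\circ\beta^\vee\in\End(J)=\Z.$$
We view maps $\phi,\psi:Y\to C$ as maps to $J$. Then $\pair{\phi}{\psi}=\phi_*\psi^*$ and $\pair{\phi}{\phi}=\deg\phi$. Pulling back to a finite cover of $Y$ multiplies the form by the degree of the cover, and so preserves angles. The Lefschetz coincidence formula reads
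\begin{equation}\label{lefschetz}
\deg\,(\phi,\psi)^*\Delta=\deg\phi+\deg\psi-2g\pair{\phi}{\psi}.
\end{equation}
If $\phi\neq\psi$, the left side is the degree of an effective divisor.

\begin{prop}\label{angle}
Let $\phi,\psi:Y\to C$ be nonconstant, with $\phi\neq\pm\psi$. Then $\cos^2\theta_{\phi,\psi}\leq\gamma$.
\end{prop}

\begin{proof}
We may assume that $Y$ is the normalization of its image $\Gamma\subseteq C\times C$. Put $d:=\deg\phi$, $e:=\deg\psi$, and $k:=\pair{\phi}{\psi}\in\Z$, so that $\cos^2\theta_{\phi,\psi}=k^2/(de)$. After swapping the maps and changing a sign, we may assume $d\leq e$ and $k\geq 0$. Since $\gamma>1/g$, we may also assume that $k^2/(de)>1/g$. Together with \eqref{lefschetz}, this gives
\begin{equation}\label{twoineqs}
de<gk^2,\qquad d+e\geq 2gk.
\end{equation}

As $\End(J)=\Z$, the classes $F_1,F_2,\Pi$ span the N\'eron--Severi group of $C\times C$. Their intersection numbers with $\Gamma$ are $d$, $e$, and $2gk$. So $\Gamma\equiv eF_1+dF_2-k\Pi$ and $\Gamma^2=2de-2gk^2<0$. By Riemann--Hurwitz for $\psi$ and adjunction,
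$$(2g-2)e\leq 2g(Y)-2\leq 2de-2gk^2+(2g-2)(d+e).$$
Therefore
\begin{equation}\label{adjunction}
gk^2\leq d(e+g-1),\qquad\text{that is,}\qquad\cos^2\theta_{\phi,\psi}\leq\frac1g\Big(1+\frac{g-1}{e}\Big).
\end{equation}
It remains to show that $e$ is large.

We first claim that $d\geq g$. Since $\psi_*\phi^*=k$, there is a $c\in J(\Kbar)$ such that
\begin{equation}\label{trace}
\sum_{\phi(q)=P}\psi(q)=kP+c\qquad\text{for all }P\in C,
\end{equation}
the sum being taken with multiplicity. Let $P$ be general, and let $x_1,\ldots,x_d$ be the $x$-coordinates of the points $\psi(q)$ in this sum. None of them equals $x(P)$, because $\phi\neq\pm\psi$. Differentiating \eqref{trace} and pairing with the forms $x^i\,dx/y$, $0\leq i<g$, we find scalars $\lambda_j$ such that
$$\sum_j\lambda_jp(x_j)=k\,p(x(P))$$
for every polynomial $p$ of degree less than $g$. If $d<g$, the choice $p(X)=\prod_j(X-x_j)$ gives $k=0$, contrary to \eqref{twoineqs}. This proves the claim.

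Suppose that $g\geq 3$. By \eqref{twoineqs} we have $(d+e)^2>4gde$, so $e/d>4g-3$. Thus $e>g(4g-3)>4g(g-1)$. Now \eqref{adjunction} gives $\cos^2\theta_{\phi,\psi}\leq(4g+1)/(4g^2)\leq 13/36$.

Suppose that $g=2$. By \eqref{twoineqs} we have $d(4k-d)<2k^2$ and $d^2<2k^2$. Hence
\begin{equation}\label{genustwo}
d<(2-\sqrt2)k,\qquad e\geq 4k-d>(2+\sqrt2)k.
\end{equation}

We next rule out $d=2$. In that case $k\geq 4$ and $e<k^2$. The involution $(P,Q)\mapsto(-P,-Q)$ fixes $F_1$, $F_2$, and $\Pi$. It therefore preserves $\Gamma$, because $\Gamma^2<0$. So the left side of \eqref{trace} is an odd function of $P$, and $2c=0$. Let $\sigma$ be the involution of the double cover $\phi$. Then \eqref{trace} says that $\psi+\psi\sigma=k\phi+c$, and taking norms gives $\pair{\psi}{\psi\sigma}=k^2-e$. The maps $\psi$ and $-\psi\sigma$ are distinct, so by \eqref{lefschetz} they coincide on a divisor of degree
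$$2e+4(k^2-e)>2k^2\geq 32.$$
This divisor is a subscheme of $\phi^{-1}(S)$, where $S:=C\cap[k]^{-1}(-c)$. The scheme $S$ is reduced, since $[k]$ is \'etale, and it consists of torsion points. By Theorem \ref{generic} it has at most $6$ points. So the divisor has degree at most $12$, a contradiction.

Thus $d\geq 3$, and $k\geq 6$ by \eqref{genustwo}. If $k\geq 7$, then \eqref{genustwo} gives $e\geq 24$. If $k=6$, then \eqref{genustwo} gives $d=3$, and \eqref{adjunction} gives $e\geq 23$. In either case \eqref{adjunction} yields $\cos^2\theta_{\phi,\psi}\leq\frac12\cdot\frac{24}{23}=\gamma$.
\end{proof}

In genus two, Proposition \ref{angle} leaves room for four lines in a plane. This does not happen when the relations hold exactly, rather than modulo constants.

\begin{prop}\label{nofour}
Let $g=2$. Let $\phi_1,\ldots,\phi_4:Y\to C$ be nonconstant, with $\phi_i\neq\pm\phi_j$ for $i\neq j$. Then they generate a subgroup of $\Mor(Y,J)$ of rank at least $3$.
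\end{prop}

\begin{proof}
Suppose that the rank is at most $2$. By Proposition \ref{angle}, any two of the $\phi_i$ are independent. So any three satisfy a relation in $\Mor(Y,J)$ with nonzero integer coefficients.

The four maps cannot be pairwise orthogonal. After renumbering and changing a sign, we have $\pair{\phi_1}{\phi_2}<0$. By \eqref{lefschetz}, there is then a point $q\in Y$ at which $(\phi_1,\phi_2)^*\Delta$ has larger multiplicity than $(\phi_1,-\phi_2)^*\Delta$. Let $v$ be the valuation at $q$, and let $P:=\phi_1(q)=\phi_2(q)$.

Choose a basis $\omega,\omega'$ of the regular differentials on $C$ with $\omega(P)\neq 0$ and $\omega'(P)=0$. Then $u:=\omega'/\omega$ is a coordinate on $C/\{\pm1\}=\PP^1$ which vanishes at $P$. The functions $u_i:=u\circ\phi_i$ are distinct.

\emph{Step 1: a third map comes close.} The map $\phi\mapsto(\phi^*\omega,\phi^*\omega')$ is additive on $\Mor(Y,J)$. Its values at $\phi_1$ and $\phi_2$ are independent over $\Kbar(Y)$, since $u_1\neq u_2$. Hence $u_1,\ldots,u_4$ are the images of four distinct points of $\PP^1(\Q)$ under an element of $\mathrm{PGL}_2(\Kbar(Y))$. Their cross-ratio is therefore a nonzero constant, and
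$$v(u_1-u_2)+v(u_3-u_4)=v(u_1-u_3)+v(u_2-u_4).$$
Suppose that $v(u_1-u_3)$ and $v(u_1-u_4)$ were both less than $v(u_1-u_2)$. Then $v(u_2-u_4)=v(u_1-u_4)$. The identity would make $v(u_3-u_4)$ less than both $v(u_1-u_3)$ and $v(u_1-u_4)$, which is impossible. So we may assume that
\begin{equation}\label{close}
v(u_1-u_3)\geq v(u_1-u_2)>0.
\end{equation}
Thus $\phi_3(q)=\pm P$, and after changing the sign of $\phi_3$ we have $\phi_3(q)=P$.

Let $z:=\int_P\omega$, a formal parameter at $P$, and write $\int_P\omega'=G(z)$, so that $G'(z)=u$. If $P$ is not a Weierstrass point, then $G=bz^2+\cdots$ with $b\neq 0$. If $P$ is a Weierstrass point, then the hyperelliptic involution is $z\mapsto-z$, and $G=bz^3+\cdots$ with $b\neq 0$. For $i\leq 3$ put $z_i:=z\circ\phi_i$. These are distinct nonzero elements of the maximal ideal of the completed local ring at $q$.

In the Weierstrass case, the choice of $q$ means that $v(z_1-z_2)>v(z_1+z_2)$. So $z_2/z_1$ takes the value $1$ at $q$. Then so does $u_2/u_1$, and by \eqref{close} so does $u_3/u_1$. After changing the sign of $\phi_3$ if necessary, $z_3/z_1$ also takes the value $1$ at $q$.

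\emph{Step 2: three collinear points.} Write $c_1\phi_1+c_2\phi_2+c_3\phi_3=0$ with nonzero integers $c_i$. Pulling back $\omega$ and $\omega'$ and integrating from $q$, we get
$$\sum_i c_iz_i=0,\qquad\sum_i c_iG(z_i)=0.$$
We also have $\sum_ic_i=0$. In the Weierstrass case, this follows on dividing the first equation by $z_1$ and evaluating at $q$. In the other case, evaluating the relation at $q$ gives $(\sum_ic_i)P=0$, and $P$ is not torsion by Theorem \ref{generic}.

So the three vectors $(1,z_i,G(z_i))$ are linearly dependent. Their determinant, divided by the Vandermonde determinant of the $z_i$, is the divided difference $G[z_1,z_2,z_3]$, which must therefore vanish. If $P$ is not a Weierstrass point, the divided difference takes the value $b$ at $q$. If $P$ is a Weierstrass point, it equals $b(z_1+z_2+z_3)$ plus terms of higher degree in the $z_i$, so its quotient by $z_1$ takes the value $3b$ at $q$. In both cases we have a contradiction.
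\end{proof}

\subsection{Small points.}
We begin with a well-known fact.

\begin{lem}\label{sections}
$C(K)=\{\infty\}$.
\end{lem}

\begin{proof}
The curve $C$ is not isotrivial, so $C(K)$ is finite by the theorem of Manin and Grauert \cite{Gr}. Write $\lambda\cdot a:=(\lambda^{2i}a_i)_i$. The group $\Q^\times$ acts on the affine points of $C(K)$ by
$$(x(a),y(a))\mapsto\big(\lambda^{-2}x(\lambda\cdot a),\ \lambda^{-2g-1}y(\lambda\cdot a)\big).$$
Each point is fixed by infinitely many $\lambda$, hence by all $\lambda$. Taking $\lambda=-1$ gives $y=0$. But the generic $f$ has no root in $K$.
\end{proof}

\begin{prop}\label{transfer}
Fix $B$, $r$, and $N\geq 1$. Suppose that the set of $f\in\F_g$ with $r(f)=r$ and $\#\I_f\geq N$ has positive upper density. Then there are a smooth connected projective curve $Y/\Kbar$ and nonconstant maps $\phi_1,\ldots,\phi_N:Y\to C$, with $\phi_i\neq\pm\phi_j$ for $i\neq j$, which generate a subgroup of $\Mor(Y,J)$ of rank at most $r$.
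\end{prop}

\begin{proof}
We may restrict to good $f$. For each such $f$, choose distinct $P_1,\ldots,P_N\in\I_f$. They generate a lattice $\Lambda$ of rank $s\leq r$. By Hermite reduction, $\Lambda$ has a basis $b_1,\ldots,b_s$ with $\prod_j|b_j|\ll_r\operatorname{covol}(\Lambda)$. Write $P_i=\sum_jm_{ij}b_j$. Cramer's rule and Hadamard's inequality give
$$|m_{ij}|\ll_r\frac{|P_i|}{|b_j|}\leq\sqrt B,$$
because $f$ is good. So there are finitely many possibilities for $s$ and $(m_{ij})$. We pass to a set of $f$ of positive upper density on which they are constant.

Let $U\subseteq\mathbb{A}^{2g}_\Q$ be the complement of the discriminant locus. Let $\mathcal C\subseteq\mathcal J$ be the universal curve and Jacobian over $U$. The tuples $(f,b_1,\ldots,b_s)$ form a set $\Sigma$ of rational points on the fibre power $\mathcal J^s$. Choose an irreducible component $Z$ of the Zariski closure of $\Sigma$ such that the $f$ arising from $\Sigma\cap Z$ have positive upper density. Then $Z$ dominates $U$. The morphisms $\pi_i:=\sum_jm_{ij}\mathrm{pr}_j$ send $\Sigma$ into $\mathcal C$, so they send $Z$ into $\mathcal C$. On $Z$ we have $\pi_i\neq\pm\pi_j$ for $i\neq j$, since $P_i\neq\pm P_j$.

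We claim that $\pi_i(Z)=\mathcal C$ for each $i$. Suppose not. The set $W:=\pi_i(Z)$ is closed and irreducible, and it dominates $U$. So its generic fibre is a closed point of $C$. This point is not $\infty$, because $P_i\neq\infty$. By Lemma \ref{sections} it has degree at least $2$ over $K$. The image of $W(\Q)$ in $U(\Q)$ is therefore thin. There is a $\delta>0$ such that, for infinitely many primes $p$, the integral points of this thin set miss a proportion at least $\delta$ of the residue classes modulo $p$ (see \cite[\S3.6]{Se}). By the Chinese remainder theorem they have density zero in $\F_g$. This contradicts the choice of $Z$ and proves the claim.

Let $Z'$ be an irreducible component of the geometric generic fibre of $Z\to U$. These components are conjugate over $K$, and the $\pi_i$ are defined over $K$. So on $Z'$ each $\pi_i$ is nonconstant, and $\pi_i\neq\pm\pi_j$ for $i\neq j$. Choose $z\in Z'(\Kbar)$ with $\pi_i(z)\neq\pm\pi_j(z)$ for all $i\neq j$. Then choose $z'\in Z'(\Kbar)$ with $\pi_i(z')\neq\pi_i(z)$ for all $i$. Any two points of an irreducible variety lie on an irreducible curve in it. Let $Y$ be the normalization of such a curve through $z$ and $z'$, and let $\phi_i$ be the pullback of $\pi_i$. The $\phi_i$ lie in the group generated by the $s$ projections $Y\to J$, so they have all the required properties.
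\end{proof}

\begin{cor}\label{small}
Fix $B$ and $r$. Outside a set of density zero, every $f\in\F_g$ with $r(f)=r$ satisfies $\#\I_f\leq L(r,\gamma)$. If $g=r=2$, the bound may be replaced by $3$.
\end{cor}

\begin{proof}
Modulo constants, the maps in Proposition \ref{transfer} are nonzero vectors spanning a Euclidean space of dimension at most $r$. So $N\leq L(r,\gamma)$ by Proposition \ref{angle}. If $g=r=2$, then $N\leq 3$ by Proposition \ref{nofour}.
\end{proof}

\subsection{Large points.}
We use Weil's height machine with parameters. Let $D$ be a $\Q$-divisor on $C\times C$ defined over $K$. It gives a height $h_D$ on $C_f(\Q)^2$ for all $f$ outside some hypersurface. The usual properties hold with $O_D(h(f))$ in place of $O(1)$. Indeed, each property is proved from finitely many polynomial identities with coefficients in $K$, and these coefficients specialize to numbers of height $O(h(f))$. In particular,
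$$h_D(P,Q)\geq-O_D(h(f))$$
if $D$ is ample, or if $D$ is effective and $(P,Q)$ lies outside its support. Likewise $\hat h=h_\Theta+O(h(f))$, by \cite[Theorem A]{Si}.

The restriction of $\Theta$ to $C$ is linearly equivalent to $g\cdot\infty$. If $m$ is the addition map, the restriction of $m^*\Theta-\mathrm{pr}_1^*\Theta-\mathrm{pr}_2^*\Theta$ to $C\times C$ is linearly equivalent to $\Pi$ (see \cite[\S A.8]{HS}). So, up to $O(h(f))$,
\begin{equation}\label{heights}
h_{F_1}(P,Q)=\frac{|P|^2}{g},\qquad h_{F_2}(P,Q)=\frac{|Q|^2}{g},\qquad h_\Pi(P,Q)=2\pair{P}{Q}.
\end{equation}

\begin{lem}\label{ample}
Let $s,t$ be positive rational numbers with $t^2>\gamma$ and $t(s+s^{-1})>2$. Then the divisor $V_{s,t}:=gt(sF_1+s^{-1}F_2)-\Pi$ on $C\times C$ is ample.
\end{lem}

\begin{proof}
We apply the Nakai--Moishezon criterion over $\Kbar$. We have $V_{s,t}^2=2g(gt^2-1)>0$, and $V_{s,t}$ has positive degree on the fibres of both projections. On the graph of $\pm1$ it has degree $gt(s+s^{-1})\mp 2g>0$.

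For any other irreducible curve $\Gamma$, the two projections from its normalization satisfy the hypotheses of Proposition \ref{angle}. Let $d$ and $e$ be their degrees and $k$ their inner product. Then
\[V_{s,t}\cdot\Gamma=gt(sd+s^{-1}e)-2gk\geq 2g\sqrt{de}\,(t-\sqrt\gamma)>0.\qedhere\]
\end{proof}

\begin{prop}\label{gap}
Let $\eps>0$. There are a constant $B$ and a hypersurface in $\mathbb{A}^{2g}$ with the following property. For $f\in\F_g$ outside the hypersurface, any two distinct $P,Q\in\II_f$ satisfy $\cos^2\theta_{P,Q}\leq\gamma+\eps$.
\end{prop}

\begin{proof}
Choose a rational $t>\sqrt\gamma$ and an $\eta>0$ with $(1+\eta)t<\sqrt{\gamma+\eps}$. Put $\rho_0:=10^5g^{5/2}$. Choose a finite set $S$ of positive rationals such that every number in $[1,\rho_0]$ is within a factor $1+\eta$ of an element of $S$. We discard the hypersurfaces needed to apply the height machine to $\Delta$ and to the $V_{s,t}$ with $s\in S$.

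We have $P\neq\pm Q$. After swapping the points and replacing $Q$ by $-Q$ if necessary, we may assume that $\rho:=|Q|/|P|\geq 1$ and $\pair{P}{Q}\geq 0$. Take $B\geq B_0$. If $\rho\geq\rho_0$, then Theorem \ref{vojta} gives $\cos^2\theta_{P,Q}\leq 1.01/g<\gamma$.

Otherwise, choose $s\in S$ within a factor $1+\eta$ of $\rho$. Suppose first that $t(s+s^{-1})>2$. Then Lemma \ref{ample} and \eqref{heights} give
$$2\pair{P}{Q}\leq t\big(s|P|^2+s^{-1}|Q|^2\big)+O_\eps(h(f)).$$
Dividing by $2|P||Q|$, which exceeds $Bh(f)$, we get
$$\cos\theta_{P,Q}\leq\frac t2\Big(\frac s\rho+\frac\rho s\Big)+O_\eps(B^{-1})\leq(1+\eta)t+O_\eps(B^{-1}).$$

Suppose instead that $t(s+s^{-1})\leq 2$. We use the effective divisor $\Delta=F_1+F_2-\Pi$, as in Mumford's gap principle. Since $P\neq Q$, it gives
$$\cos\theta_{P,Q}\leq\frac{\rho+\rho^{-1}}{2g}+O(B^{-1})\leq\frac{1+\eta}{gt}+O(B^{-1})\leq(1+\eta)t+O(B^{-1}),$$
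where the last step uses $gt^2>1$. In both cases the claim follows once $B$ is large enough.
\end{proof}

\begin{cor}\label{large}
Fix $r$. There is a $B$ such that, outside a set of density zero, every $f\in\F_g$ with $r(f)=r$ satisfies $\#\II_f\leq L(r,\gamma)$.
\end{cor}

\begin{proof}
By compactness of the unit sphere, $L(r,\gamma+\eps)=L(r,\gamma)$ for some $\eps>0$. Apply Proposition \ref{gap} with this $\eps$.
\end{proof}

\subsection{Packing lines.}
We use the linear programming bound of Delsarte--Goethals--Seidel \cite{DGS}. Let $r\geq 3$, and let $p$ be a real polynomial with $p\leq 0$ on $[0,\tau]$. Suppose that $p(X^2)$ is a nonnegative combination of the Gegenbauer polynomials for the sphere $S^{r-1}$, and that the coefficient $p_0$ of the constant polynomial $1$ is positive. Then
\begin{equation}\label{delsarte}
L(r,\tau)\leq p(1)/p_0.
\end{equation}
The following consequence is a bound of the kind introduced by Sidelnikov \cite{Sid}.

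\begin{lem}\label{powers}
Let $r\geq 3$ and $k\geq 1$, and put
$$\mu_k(r):=\prod_{i=0}^{k-1}\frac{2i+1}{2i+r},\qquad\nu_k(r):=\frac{2k+1}{2k+r}.$$
If $\tau<\nu_k(r)$, then
$$L(r,\tau)\leq\frac{1-\tau}{\mu_k(r)\,(\nu_k(r)-\tau)}.$$
\end{lem}

\begin{proof}
For $0\leq j\leq k$, the coefficient in $X^{2k}$ of the Gegenbauer polynomial of degree $2j$ is
$$\frac{(2k)!}{4^k\,(k-j)!\,\Gamma(k+j+r/2)}$$
times a positive number depending only on $j$ and $r$. For $j=0$ the coefficient is $\mu_k(r)$. Passing from $k$ to $k+1$ multiplies the $j$th coefficient by
$$\frac{(k+1)(2k+1)}{2(k+1-j)(k+j+r/2)}.$$
This is at least $\nu_k(r)$, with equality for $j=0$, because
$$(k+1-j)(k+j+r/2)=(k+1)(k+r/2)-j(j+r/2-1).$$
So \eqref{delsarte} applies to $p(T)=T^k(T-\tau)$, with $p_0=\mu_k(r)(\nu_k(r)-\tau)$.
\end{proof}

\begin{lem}\label{packing}
Write $L(r):=L(r,12/23)$. Then $L(0)=0$, $L(1)=1$, and $L(2)\leq 4$. For $r\geq 3$ we have $1+4L(r)\leq 5\cdot 3^{r-1}$.
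\end{lem}

\begin{proof}
Put $\tau:=12/23$, so that $\sqrt\tau=0.7223\ldots$. The cases $r\leq 1$ are clear. Among five lines through the origin of the plane, two meet at an angle of at most $36^\circ$, and $\cos 36^\circ>0.8$. So $L(2)\leq 4$.

For $r=3$ we use Robinson's theorem \cite{Ro}: among any $24$ points of $S^2$, two are at angular distance at most $43.69\ldots^\circ$. The cosine of this angle is $0.7230\ldots>\sqrt\tau$. Twelve lines give $24$ points, so $L(3)\leq 11$, as required.

For $r=4$, take $p(T)=(T-\frac1{16})^2(T-\tau)$. In terms of $T=X^2$, the relevant Gegenbauer polynomials are
$$U_2=4T-1,\qquad U_4=16T^2-12T+1,\qquad U_6=64T^3-80T^2+24T-1.$$
We have
$$1024\,p=16\,U_6+(72-64\tau)U_4+(121-160\tau)U_2+(65-100\tau),$$
and all four coefficients are positive. So
$$L(4)\leq\frac{900(1-\tau)}{65-100\tau}=\frac{9900}{295}<34,$$
and $1+4L(4)\leq 133<135$.

For $r\geq 5$ we apply Lemma \ref{powers} with $k=r-1$. Put $b_r:=1/\mu_{r-1}(r)$. Then $b_5=33$, $b_6=256/3$, $b_7=221$, and
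$$\frac{b_{r+2}}{b_r}=\frac{3(9r^2-4)}{4r^2-1}<9.$$
For $r=5$ we have $\nu_4(5)=9/13$, which gives $L(5)\leq 92$ and $1+4L(5)<405$. For $r\geq 6$ we use $\nu_{r-1}(r)>2/3$, which gives $L(r)\leq\frac{33}{10}b_r$. The inequality $1+\frac{66}{5}b_r\leq 5\cdot 3^{r-1}$ holds for $r=6$ and $r=7$. It follows for all $r\geq 6$ by induction.
\end{proof}

\subsection{Conclusion of the proof.}

\begin{lem}\label{averaging}
Let $M:\Z_{\geq 0}\to\R_{\geq 0}$. Suppose that, for each $r$, the set of $f\in\F_g$ with $r(f)=r$ and $\#C_f(\Q)>M(r)$ has density zero. Then $\#C_f(\Q)\leq M(r(f))$ for $100\%$ of $f$, and
$$\Avg_{\F_g}(\#C_f(\Q))\leq\Avg_{\F_g}(M(r(f))).$$
\end{lem}

\begin{proof}
Fix $R$. By Theorem \ref{selmer}, the $f$ with $r(f)>R$ have upper density at most $3\cdot 2^{-R}$. Letting $R\to\infty$ gives the first claim.

By Theorem \ref{uniform}, the $f$ with $r(f)>R$ satisfy $\#C_f(\Q)\ll 0.95^R\cdot 2^{r(f)}$. They therefore contribute $O(0.95^R)$ to the average. The $f$ with $r(f)\leq R$ and $\#C_f(\Q)>M(r(f))$ have density zero, and each of these curves has $O(1.9^R)$ rational points. They contribute nothing. So
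$$\Avg_{\F_g}(\#C_f(\Q))\leq\Avg_{\F_g}(M(r(f)))+O(0.95^R),$$
and we again let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{typical}]
Let $g=2$ and fix $r$. Take $B$ from Corollary \ref{large}, and apply Corollary \ref{small} with this $B$. By \eqref{count} and Lemma \ref{packing}, outside a set of density zero every $f$ with $r(f)=r$ satisfies
$$\#C_f(\Q)\leq\begin{cases}1&\text{if }r=0,\\ 1+2\cdot 1+2\cdot 1=5&\text{if }r=1,\\ 1+2\cdot 3+2\cdot 4=15&\text{if }r=2,\\ 1+4L(r)&\text{if }r\geq 3.\end{cases}$$
In every case this is at most $5\cdot 3^{r-1}$. Lemma \ref{averaging} now gives Theorem \ref{typical}. Together with Theorem \ref{selmer}, it also gives
\[\Avg_{\F_2}(\#C_f(\Q))\leq\frac53\Avg_{\F_2}(3^{r(f)})\leq\frac{20}{3}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{proportions}]
We have $\Avg_{\F_2}(3^{r(f)}-1)\leq 3$. So the $f$ with $r(f)\geq 2$ have upper density at most $3/8$, and those with $r(f)\geq 3$ have upper density at most $3/26$. Now apply Theorem \ref{typical}.
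\end{proof}

\section{Curves of higher genus}

For $g\geq 3$ we must use the $2$-Selmer group in place of the $3$-Selmer group. The smaller value of $\gamma$ makes up for this.

\begin{lem}\label{packinghigher}
For all $r\geq 0$ we have $L(r,13/36)\leq\frac54(2^r-1)$.
\end{lem}

\begin{proof}
For $r=0,1,2$ the left side is at most $0,1,3$ respectively. For $(r,k)=(3,1)$ and $(5,2)$, Lemma \ref{powers} gives the bounds $345/43$ and $115/3$, and both suffice.

Let $r=2k+2\geq 4$. Then $\mu_k(r)=4^{-k}$ and $\nu_k(r)=1/2$. So Lemma \ref{powers} gives the bound $\frac{23}{20}\cdot 2^r\leq\frac54(2^r-1)$.

Let $r=2k+3\geq 7$. Then $\nu_k(r)\geq 5/11$, and
$$\big(4^k\mu_k(r)\big)^2=\prod_{i=0}^{k-1}\Big(\frac{2k+2+2i}{2k+3+2i}\Big)^2\geq\prod_{i=0}^{k-1}\frac{2k+1+2i}{2k+3+2i}=\frac{2k+1}{4k+1}>\frac12.$$
So Lemma \ref{powers} gives the bound $\frac{253}{37}\sqrt2\cdot 4^k<1.21\cdot 2^r\leq\frac54(2^r-1)$.
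\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
Fix $r$, and take $B$ from Corollary \ref{large}. By \eqref{count}, Corollaries \ref{small} and \ref{large}, and Lemma \ref{packinghigher}, outside a set of density zero every $f\in\F_g$ with $r(f)=r$ satisfies
$$\#C_f(\Q)\leq 1+4L(r,13/36)\leq 5\cdot 2^r-4.$$
Lemma \ref{averaging} gives the first claim. With Theorem \ref{selmer}, it bounds the average by $5\cdot 3-4=11$.
\end{proof}

\end{document}
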